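\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand\GG{\mathbb G}\newcommand\TT{\mathbb T}\newcommand\RR{\mathbb R}
\newcommand\ex{\mathbb E}\newcommand\pr{\mathbb P}
\newcommand\cB{\mathcal B}\newcommand\cE{\mathcal E}\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}\newcommand\cV{\mathcal V}\newcommand\cF{\mathcal F}
\newcommand\fm{\mathfrak m}\newcommand\fu{\mathfrak u}\newcommand\fs{\mathfrak s}
\newcommand\BP{\mathrm{BP}}\newcommand\Po{\mathrm{Po}}\newcommand\dd{\,\mathrm d}
\newcommand\Var{\mathrm{Var}}\newcommand\Cov{\mathrm{Cov}}
\newcommand\dist{\mathrm{dist}}\newcommand\Lip{\mathrm{Lip}}
\newcommand\eps{\varepsilon}\newcommand\vh{\boldsymbol h}\newcommand\vd{\boldsymbol d}

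\title{The limit law of the free energy of ferromagnets on Erd\H os--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be the partition function of any ferromagnetic two-spin system with independent, identically distributed external fields of finite variance on the sparse random graph $\GG(n,m)$. We prove that at every temperature $(\log Z-nf)/\sqrt n$ converges in distribution. Here $f$ is the largest Bethe free energy of a Belief Propagation fixed point, and the limit is the maximum of an explicit centred Gaussian process indexed by the fixed points that attain $f$. No uniqueness or non-degeneracy assumption is made. The same holds for the Potts and random cluster models with $q\geq2$. For the random field Ising model the limit is Gaussian exactly when there is no phase coexistence. For the zero-field Potts model with $q>2$ it is not Gaussian at the critical temperature.
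\hfill[MSc:~05C80,~82B44,~60F05]
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The free energy of the ferromagnetic Ising model in a homogeneous field on the Erd\H os--R\'enyi graph is well understood. Dembo and Montanari~\cite{DM} found its leading order. Coja-Oghlan, Kaaser, Rolvien, Zakharov and Zampetakis~\cite{CKRZZ} proved a central limit theorem around the mean in a positive field, and in zero field at all but countably many low temperatures. They also obtained the limit law at high temperature. Prodromidis and Sly~\cite{PS} treated the critical point.

In that model the relevant phase is known in advance: it is the one induced by the all-plus boundary condition. Other ferromagnets lack this property. In the Potts model and in the random field Ising model an extreme boundary condition may induce a metastable phase, and phases with different fluctuations can compete. The purpose of this paper is to find the limit law for these models at all parameter values.

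We use spins $0$ and $1$. Fix $d>0$, a real random variable $\vh$ of finite variance, and a symmetric function $\psi:\{0,1\}^2\to(0,\infty)$ that is \emph{ferromagnetic}, meaning that $\det\psi=\psi(0,0)\psi(1,1)-\psi(0,1)^2>0$. Let $\GG=\GG(n,m)$ be the uniformly random graph on $[n]$ with $m=dn/2+o(\sqrt n)$ edges, and give its vertices independent copies $h_v$ of $\vh$. For $b\in\RR$ put
\[
Z_\GG(b)=\sum_{\sigma\in\{0,1\}^n}\ \prod_{vw\in E(\GG)}\psi(\sigma_v,\sigma_w)\prod_{v}\exp\big(h_v(\sigma_v-\tfrac12)+b\sigma_v\big),\qquad Z_\GG=Z_\GG(0).
\]
The Ising model with fields $h_v/2$ is the case $\psi(s,s')=\exp(\beta(2s-1)(2s'-1))$.

Extend $\psi$ to $[0,1]^2$ so that it is affine in each argument, and set
\[
\varphi=\log\psi,\qquad \fu(x)=\varphi(1,x)-\varphi(0,x),\qquad \fs(t)=e^t/(1+e^t).
\]
Let $\cP$ be the set of probability measures on $[0,1]$, and write $\fm(\pi)$ for the mean of $\pi\in\cP$. Let $\vh$, $\vd\sim\Po(d)$ and samples $x_1,x_2,\ldots$ from $\pi$ be independent. The \emph{Belief Propagation operator} sends $\pi$ to the law $\BP(\pi)$ of $\fs(\vh+\sum_{i\leq\vd}\fu(x_i))$. Define
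\[
a_\pi(h)=\ex\log\Big(e^{-h/2}\prod_{i\leq\vd}\psi(0,x_i)+e^{h/2}\prod_{i\leq\vd}\psi(1,x_i)\Big),\qquad
\cV(\pi)=\ex\, a_\pi(\vh),\qquad \cE(\pi,\pi')=\iint\varphi\dd\pi\dd\pi'.
\]
The \emph{Bethe free energy} is $\cB(\pi)=\cV(\pi)-\frac d2\cE(\pi,\pi)$. The fixed points of $\BP$ form a non-empty compact set, so we can put
\[
f=\max\{\cB(\pi):\BP(\pi)=\pi\},\qquad \cM=\{\pi:\BP(\pi)=\pi,\ \cB(\pi)=f\}.
\]
We call the elements of $\cM$ \emph{phases}.

\subsection{Results}
\subsubsection{Two-spin systems}
Each phase comes with a Gaussian variable. To describe the covariances we use a version of the coupled recursion of~\cite{CKRZZ}. Let $t\in[0,1]$. Given a probability measure on $[0,1]^2$, draw samples $(x_i,x_i')$, $(y_i,y'_i)$, $(z_i,z_i')$ from it. Draw $\vh$, $\vd_0\sim\Po(dt)$ and $\vd_1,\vd_2\sim\Po(d(1-t))$ as well, all independently. The operator $\BP_t^\otimes$ returns the law of
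\[
\Big(\fs\big(\vh+\sum_{i\leq\vd_0}\fu(x_i)+\sum_{i\leq\vd_1}\fu(y_i)\big),\ \fs\big(\vh+\sum_{i\leq\vd_0}\fu(x'_i)+\sum_{i\leq\vd_2}\fu(z'_i)\big)\Big).
\]
For $\pi,\pi'\in\cM$ let $\pi\otimes_t\pi'=\lim_{k\to\infty}(\BP_t^\otimes)^k(\pi\otimes\pi')$. With $(x_1,x_1')$, $(x_2,x_2')$ drawn independently from $\pi\otimes_t\pi'$, put
\begin{equation}\label{eqSigma}
\Sigma(\pi,\pi')=\Cov\big(a_\pi(\vh),a_{\pi'}(\vh)\big)+\frac d2\int_0^1\Cov\big(\varphi(x_1,x_2),\varphi(x_1',x_2')\big)\dd t.
\end{equation}

\begin{theorem}\label{thm_main}
For all $d,\psi,\vh$ as above, the limits $\pi\otimes_t\pi'$ exist and $\Sigma$ is the covariance of a continuous centred Gaussian process $(W(\pi))_{\pi\in\cM}$. In distribution,
\[
\lim_{n\to\infty}\frac{\log Z_\GG-nf}{\sqrt n}=\max_{\pi\in\cM}W(\pi).
\]
More generally, the function $z\mapsto n^{-1/2}(\log Z_\GG(z/\sqrt n)-nf)$ converges in distribution, locally uniformly, to $z\mapsto\max_{\pi\in\cM}\{W(\pi)+z\,\fm(\pi)\}$.
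\end{theorem}

The centring is the Bethe value itself. This is essential at coexistence, where a shift of order $\sqrt n$ between two phases would change the law of the maximum. The theorem includes critical points, and $\cM$ is not assumed to be finite.

The limit $f_b=\lim n^{-1}\ex\log Z_\GG(b)$ exists and is convex in $b$. It is therefore differentiable at all but countably many $b$.

\begin{corollary}\label{cor_main}
\begin{enumerate}[(i)]
\item We have $\ex\log Z_\GG=nf+\sqrt n\,\ex\max_\cM W+o(\sqrt n)$.
\item The limit $\max_\cM W$ is Gaussian, possibly degenerate, if and only if all $W(\pi)$ are almost surely equal. Moreover, $|\cM|=1$ if and only if $b\mapsto f_b$ is differentiable at $0$.
\item Suppose that $\vh$ is not constant. Then the limit is Gaussian if and only if $|\cM|=1$. Almost surely $W$ has a unique maximiser $\hat\pi$. The law of $n^{-1}\sum_v\sigma_v$ under the Boltzmann distribution converges in distribution to the point mass at $\fm(\hat\pi)$.
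\end{enumerate}
\end{corollary}

Part (iii) applies to the random field Ising model. It shows that at coexistence a single phase dominates, and that the Gaussian process selects it.

\subsubsection{The Potts model}
For real $q\geq2$, $\beta>0$ and $B\geq0$ let $p=e^\beta-1$ and
\[
Z^{\mathrm{Potts}}_\GG=\sum_{A\subseteq E(\GG)}p^{|A|}\prod_{K}\big(e^{B|K|}+q-1\big),
\]
where $K$ ranges over the components of $([n],A)$. This is the random cluster partition function. For integer $q$ it is the partition function of the $q$-state Potts model with field $B$ on one colour. Let $f$, $\cM$ and $W$ belong to the two-spin system
\begin{equation}\label{eqrank2}
\psi(1,1)=1+p,\qquad\psi(0,1)=1,\qquad\psi(0,0)=1+\frac p{q-1},\qquad \vh=B-\log(q-1).
\end{equation}

\begin{theorem}\label{thm_potts}
For all $q\geq2$, $d,\beta>0$ and $B\geq0$, in distribution,
\[
\lim_{n\to\infty}\frac{\log Z^{\mathrm{Potts}}_\GG-n\big(f+\frac12(B+\log(q-1))\big)}{\sqrt n}=\max_{\pi\in\cM}W(\pi).
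\]
If $q>2$, $d>1$ and $B=0$, then there is $0<\beta_c<\log(1+q/(d-1))$ such that the limit is
\begin{enumerate}[(i)]
\item zero for $\beta<\beta_c$,
\item non-negative and unbounded, hence not Gaussian, for $\beta=\beta_c$,
\item unbounded for all $\beta>\beta_c$, and a centred Gaussian for all but countably many of them.
\end{enumerate}
\end{theorem}

We do not count the phases of the Potts model. If $\cM$ consists of the disordered phase and a single ordered one at $\beta_c$, then the limit there is the positive part of a centred Gaussian. In case (i) we only assert that the error in the Bethe formula is $o(\sqrt n)$.

\subsection{Notation}
We identify a signed measure $\xi$ on $[0,1]$ of total mass zero with its tail function $\xi(x)=\xi((x,1])$. We write $\langle g,\xi\rangle=\int_0^1g(x)\xi(x)\dd x$ and $\|\xi\|=\int_0^1|\xi(x)|\dd x$. Thus $\|\pi-\pi'\|$ is the Wasserstein distance, and $\pi\leq\pi'$ denotes stochastic domination. Integration by parts gives
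\[
\cE(\xi,\xi')=\iint\frac{\det\psi}{\psi(x,y)^2}\,\xi(x)\xi'(y)\dd x\dd y .
\]
Abbreviate $\cE(\xi)=\cE(\xi,\xi)$. This quadratic form is indefinite in general. However, its kernel is positive, so
\begin{equation}\label{eqord}
c\|\pi-\pi'\|^2\leq\cE(\pi-\pi')\leq C\|\pi-\pi'\|^2\quad\text{and}\quad\|\pi-\pi'\|=|\fm(\pi)-\fm(\pi')|\qquad\text{if $\pi,\pi'$ are comparable.}
\end{equation}
Here and below $c,C>0$ denote constants that depend only on $d,\psi,\vh$, unless we say otherwise.

For a system $G$ on $n$ vertices let $x_v$ be the Boltzmann probability of $\sigma_v=1$, and put
\[
\pi_G=\frac1n\sum_v\delta_{x_v},\qquad \eps_G=\frac1n+\frac1{n^2}\Var\Big(\sum_v\sigma_v\Big),
\]
where the variance refers to the Boltzmann distribution. Finally, $\TT$ is the $\Po(d)$ Galton--Watson tree with root $o$ and independent copies of $\vh$ on its vertices.

\section{Overview}

The proof has three steps. First we show that replacing a fraction $\tau$ of the edges by external messages drawn from a phase $\rho$ makes $\rho$ the only phase. Next we show that once $\tau\gg n^{-1/2}$, the mean free energy of this modified model equals its Bethe value up to $o(\sqrt n)$, on average over $\tau$. Finally we study the window $\tau\asymp n^{-1/2}$. There the rescaled free energy satisfies a differential inequality, which forces the original free energy to be the maximum of the modified ones.

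\subsection{First order approximation: the phases}
Let $\Theta$ be the compact set of measures $\nu$ on $[0,1]$ of mass $|\nu|\leq1$, with the bounded Lipschitz metric. For $\nu\in\Theta$ and $b\in\RR$ define a random system $G$ on $[n]$ as follows. Each ordered pair $(v,w)\in[n]^2$ carries $\Po((1-|\nu|)d/(2n))$ edges. Each vertex $v$ carries the fields $h_v$ and $b$ as before. It also carries a factor $\psi(\sigma_v,y)$ for each point $y$ of a Poisson process of intensity $d\cdot\nu$. All choices are independent. Let $F_n(\nu,b)$ be the logarithm of the partition function. We write $\ex_n$ when we need to stress the number of vertices.

Up to factors that do not depend on $\sigma$, this is again a ferromagnetic two-spin system with independent fields, now of average degree $(1-|\nu|)d$. Its Belief Propagation operator and Bethe free energy at $b=0$ are
\[
\BP_\nu(\pi)=\BP((1-|\nu|)\pi+\nu),\qquad\cB_\nu(\pi)=\cV((1-|\nu|)\pi+\nu)-\tfrac d2(1-|\nu|)\cE(\pi,\pi).
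\]
Define $f(\nu)$ and $\cM(\nu)$ accordingly, and let $\eta_\nu(\pi)=\|\BP_\nu(\pi)-\pi\|$. We need the following cavity estimates, whose errors are linear in $\eps_G$.

\begin{proposition}\label{prop_cav}
Uniformly in $\nu$, $b$, $\rho\in\cP$ and $0\leq s\leq1-|\nu|$,
\begin{align}
\frac\partial{\partial s}\Big(\ex F_n(\nu+s\rho,b)-\tfrac d2ns\,\cE(\rho,\rho)\Big)&=-\tfrac d2n\,\ex_n\cE(\pi_G-\rho)+O(n\,\ex_n\eps_G),\label{eqA}\\
\ex F_{n+1}(\nu,b)-\ex F_n(\nu,b)&=\ex_n\cB_\nu(\pi_G)+O(\ex_n\eps_G+|b|),\label{eqB}\\
\ex_n\,\eta_\nu(\pi_G)^2&=O(\ex_n\eps_G+|b|).\label{eqC}
\end{align}
Moreover, for every $1$-Lipschitz function $\Psi$ on $\cP$,
\begin{equation}\label{eqD}
|\ex_{n+1}\Psi(\pi_G)-\ex_n\Psi(\pi_G)|+\ex_{n+1}\eps_G=O(\ex_n\eps_G).
\end{equation}
\end{proposition}

We always control these errors by averaging over $b$. Indeed, $\partial_bF_n=n\,\fm(\pi_G)$ and $\partial_b\fm(\pi_G)=n\eps_G-1$, so
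\begin{equation}\label{eqavg}
|F_n(\nu,b_2)-F_n(\nu,b_1)|\leq n|b_2-b_1|,\qquad n\int_{b_1}^{b_2}\eps_G\dd b=b_2-b_1+\fm(\pi_G)\Big|_{b_1}^{b_2}.
\end{equation}

For $\pi\in\cP$, place independent samples from $\pi$ on the vertices at depth $k$ of $\TT$. Pass them up the tree by the rule $y_v=\fs(h_v+\sum_w\fu(y_w))$, where $w$ ranges over the children of $v$. Call the value at the root $Y^k_\pi$, and let $X_\pi^k=\ex[Y^k_\pi\mid\TT]$.

\begin{proposition}\label{prop_phase}
\begin{enumerate}[(i)]
\item There is $\theta<1$ such that $\ex(Y^k_\pi-X^k_\pi)^2\leq C\theta^k$ for all $\pi\in\cM$. Both sequences converge in $L^2$ to a function $X_\pi(\TT)$ with law $\pi$.
\item For every $\nu\in\Theta$ we have $n^{-1}\ex F_n(\nu,0)\to f(\nu)$.
\item Every $\cM(\nu)$ is totally ordered. If $\pi\leq\pi'$ belong to $\cM$, then $X_\pi\leq X_{\pi'}$.
\end{enumerate}
\end{proposition}

In particular, $\fm$ maps $\cM$ isometrically onto a compact subset of $[0,1]$.

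\subsection{Isolating a phase}
The functional $\cB$ need not be bounded by $f$ away from the fixed points. The next proposition shows that the excess is at most quadratic, even at a critical point.

\begin{proposition}\label{prop_iso}
\begin{enumerate}[(i)]
\item If $\rho\in\cM(\nu)$ and $0<s\leq1-|\nu|$, then $\cM(\nu+s\rho)=\{\rho\}$ and $f(\nu+s\rho)=f(\nu)+\frac d2s\,\cE(\rho,\rho)$.
\item There is $C_0$ such that $\cB_\nu(\pi)\leq f(\nu)+C_0\eta_\nu(\pi)^2$ for all $\nu\in\Theta$ and $\pi\in\cP$.
\item Let $\Delta_\nu(\pi)=f(\nu)-\cB_\nu(\pi)+(C_0+1)\eta_\nu(\pi)^2$. This function is jointly continuous and non-negative, and it vanishes exactly when $\pi\in\cM(\nu)$. There are $c,C_1>0$ such that for all $\rho\in\cM$, $\tau\in[0,1]$ and $\pi\in\cP$,
\begin{equation}\label{eqIII}
\tfrac d2\cE(\pi-\rho)+C_1\Delta_{\tau\rho}(\pi)\geq c\,(\fm(\pi)-\fm(\rho))^2.
\end{equation}
\end{enumerate}
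\end{proposition}

The two terms on the left of \eqref{eqIII} are the rates at which the centred free energy drops when we replace edges by messages and when we add vertices. By doing both at once we obtain a monotone interpolation, although $\cE$ is indefinite. This leads to the following bounds on
\[
R_n(\rho,\tau,b)=F_n(\tau\rho,b)-nf(\tau\rho)\qquad(\rho\in\cM,\ 0\leq\tau\leq1).
\]

\begin{proposition}\label{prop_mean}
For all $\rho\in\cM$, $\tau\in[0,1]$ and $\tau_0\in(0,1]$,
\[
-Cn^{3/8}\leq\ex R_n(\rho,\tau,0)\leq C\sqrt n,\qquad\frac1{\tau_0}\int_0^{\tau_0}\ex R_n(\rho,\tau,0)\dd\tau\leq C\tau_0^{-1/4}n^{3/8}.
\]
\end{proposition}

\subsection{The limit law}
Let $N_n=n^{-1/2}(|E(G)|-dn/2)$ in the model with $\nu=0$.

\begin{proposition}\label{prop_lim}
The limits $\pi\otimes_t\pi'$ and the continuous process $W$ exist. Let $N\sim\mathcal N(0,d/2)$ be independent of $W$, and put $W'(\rho)=W(\rho)+\cE(\rho,\rho)N$. Then, in distribution and locally uniformly in $z$,
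\[
\Big(\frac{F_n(0,z/\sqrt n)-nf}{\sqrt n},\,N_n\Big)\longrightarrow\Big(\max_{\rho\in\cM}\{W'(\rho)+z\,\fm(\rho)\},\,N\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Fix $\gamma>0$ and condition on $|N_n|\leq\gamma$. The Poisson multigraph can then be coupled with $\GG$ so that with high probability they differ in at most $2\gamma\sqrt n$ edges. Each edge changes the free energy by $O(1)$. The conditioning does not affect the law of $W$. Now apply Proposition~\ref{prop_lim} and let $\gamma\to0$.
\end{proof}

\subsection{Discussion}
The closest earlier work is \cite{CKRZZ}. For the Ising model in a positive field, \eqref{eqSigma} reduces to their variance formula, up to the factor $d/2$ that converts $\sqrt m$ into $\sqrt n$. We take from them the computation of martingale variances by means of two correlated trees. For that model, Theorem~\ref{thm_main} adds that their centring $\ex\log Z$ equals $nf+o(\sqrt n)$. It does not supersede the finer results of \cite{CKRZZ,PS} in the regimes where the fluctuations are bounded.

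For the Potts model on graphs that look locally like a regular tree, the leading order is known~\cite{DMSS,BBC,CH,BBC2}. On random regular graphs, Helmuth, Jenssen and Perkins~\cite{HJP} analysed phase coexistence for large $q$. There the logarithms of the weights of the two phases have bounded fluctuations, driven by short cycles. On irregular graphs, Dembo, Montanari and Sun~\cite{DMS} proved the Bethe formula in part of the parameter range. We need the leading order for all parameters, so Section~\ref{sec_phase} includes a proof based on Ruozzi's inequality~\cite{Ruozzi}. The two-spin system \eqref{eqrank2} was introduced by Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC}, and Can and van der Hofstad~\cite{CH} added the field. We reduce the error of their comparison from $o(n)$ to $o(\sqrt n)$ on $\GG$.

On the complete graph the free energy depends on the disorder only through the empirical distribution of the fields. In that setting Gaussian selection of phases is well established; see Iacobelli and K\"ulske~\cite{IK}. Corrections of order $\sqrt n$ to the mean free energy of random field models, caused by the competition of two phases, were derived non-rigorously in~\cite{LMPRR}. Chatterjee~\cite{Chatterjee} proved a central limit theorem for the random field Ising free energy on the lattice.

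Several of our tools are standard. Equation \eqref{eqA} is the interpolation of Franz and Leone~\cite{FL}, and \eqref{eqB} is the Aizenman--Sims--Starr scheme~\cite{ASS}. Perturbing the field to decorrelate the spins of a ferromagnet is done, for example, in~\cite{BCM}. The supermodularity of the Bethe functional appears in~\cite{WJ}. Proposition~\ref{prop_phase}(i) is an endogeny statement in the sense of~\cite{AB}. Lemma~\ref{lem_persist} is close in spirit to the use of convexity to select solutions of Hamilton--Jacobi equations in~\cite{CMX}.

\section{Preliminaries}

\subsection{Ferromagnetic facts}
The Boltzmann distribution satisfies the FKG inequality. If $g$ depends only on the spins in $I$, then the functions $2\|g\|_\infty\sum_{v\in I}\sigma_v\pm g$ are increasing. As observed by Newman~\cite{Newman}, it follows that
\[
|\Cov(g(\sigma_I),g'(\sigma_J))|\leq4\|g\|_\infty\|g'\|_\infty\sum_{v\in I,\,w\in J}\Cov(\sigma_v,\sigma_w).
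\]

\begin{lemma}\label{lem_local}
Let $w_1,\ldots,w_k$ be independent uniform vertices of a ferromagnetic system $G$.
\begin{enumerate}[(i)]
\item The joint law of $\sigma_{w_1},\ldots,\sigma_{w_k}$ is at expected total variation distance $O(k^2\eps_G)$ from the product of its marginals.
\item Reweight the Boltzmann distribution by a function of these spins with values in $[1,\Lambda]$. Then $\pi_G$ moves by $O(k\Lambda\eps_G)$ in expectation, and $\eps_G$ grows by a factor of at most $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), split off one spin at a time using the covariance bound. For (ii), reweighting by $g$ changes $x_v$ by at most $|\Cov(\sigma_v,g)|$, and the new measure has density at most $\Lambda$.
\end{proof}

Let $H$ be the binary entropy function. For $y,y'\in[0,1]$ put
\[
\Gamma(y,y')=\max_\mu\Big\{\sum_{s,s'}\mu(s,s')\varphi(s,s')-I(\mu)\Big\}.
\]
Here $\mu$ ranges over the couplings of Bernoulli variables with means $y,y'$, and $I$ is mutual information. The function $\Gamma$ is continuous and symmetric. On $(0,1)^2$ the maximiser is the coupling of the form $\mu(s,s')\propto\psi(s,s')e^{ts+t's'}$. By Legendre duality, $\Gamma(y,y')+H(y)+H(y')$ is smooth there, and its Hessian is minus the inverse covariance matrix of $\mu$. The two spins are positively correlated under $\mu$, so
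\begin{equation}\label{eqsuper}
\partial_1\partial_2\Gamma>0.
\end{equation}

\begin{theorem}[Ruozzi~\cite{Ruozzi}]\label{thm_R}
For a ferromagnetic two-spin system on a finite simple graph and any $(y_v)\in[0,1]^V$,
\[
\log Z\geq\sum_v\big(H(y_v)+h_v(y_v-\tfrac12)\big)+\sum_{vw\in E}\Gamma(y_v,y_w).
\]
\end{theorem}

\subsection{The linearised recursion}
The function $\fu$ is smooth with $\fu'>0$ on $[0,1]$. Moreover $(\fu\circ\fs)'(t)=\fs(t+a)-\fs(t+a')$ for constants $a>a'$. Hence $\theta=\sup(\fu\circ\fs)'<1$. For $\pi\in\cP$ define the random map $\Phi(x)=\fs(\vh+\sum_{i\leq\vd}\fu(x_i)+\fu(x))$ and the operators
\[
L_\pi g(x)=d\,\ex[g(\Phi(x))\Phi'(x)],\qquad L_{\pi,\pi'}=\int_0^1L_{\pi+r(\pi'-\pi)}\dd r.
\]
Differentiating with respect to the intensity of a Poisson process gives
\begin{equation}\label{eqlin}
\langle g,\BP(\pi')-\BP(\pi)\rangle=\langle L_{\pi,\pi'}g,\pi'-\pi\rangle,\qquad\frac{\mathrm d}{\mathrm dr}\cB(\pi+r\xi)\Big|_{r=0}=d\,\cE(\BP(\pi)-\pi,\xi).
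\end{equation}
In particular, $\BP$ is order preserving, and $\BP$ and $\cB$ are Lipschitz. Write $\|g\|_{\Lip}$ for the sum of $\|g\|_\infty$ and the Lipschitz constant of $g$.

\begin{lemma}\label{lem_gap}
There are $C$ and $\kappa<1$, depending only on $\psi$, with the following property. Each $L=L_{\pi,\pi'}$ has an eigenvalue $\lambda(L)>0$, an eigenfunction $g_L$ with $C^{-1}\leq g_L\leq C$, and a probability measure $e_L$ such that
\[
\|\lambda(L)^{-k}L^kg-e_L(g)g_L\|_\infty\leq C\kappa^k\|g\|_{\Lip}\qquad\text{for all Lipschitz $g$ and $k\geq0$.}
\]
The eigenvalue depends continuously on $(\pi,\pi')$.
\end{lemma}
\begin{proof}
Use the metric $|\fu(x)-\fu(y)|$ on $[0,1]$. Every $\Phi$ contracts it by the factor $\theta$, and $\log\Phi'$ is $A_0$-Lipschitz for some $A_0=A_0(\psi)$. Let $\mathcal C_A$ be the cone of positive functions whose logarithm is $A$-Lipschitz. Then $L\mathcal C_A\subseteq\mathcal C_{\theta A+A_0}$. For $A=2A_0/(1-\theta)$ the latter set has finite diameter $D=D(\psi)$ in the Hilbert metric of $\mathcal C_A$.

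By Birkhoff's theorem, $L$ contracts that metric by the factor $\tanh(D/4)$. This gives the assertion for $g\in\mathcal C_A$ in the usual way; see \cite[Sections~1--2]{Liverani}. It extends to all Lipschitz $g\neq0$ because $g+C\|g\|_{\Lip}\in\mathcal C_A$. Continuity follows from $\log\lambda(L)=k^{-1}\log(L^k1)(0)+O(1/k)$.
\end{proof}

\subsection{Martingales}\label{sec_mart}
Let $F$ be a function of finitely many independent Poisson processes $N_e$ on $[0,1]$ and of further independent variables. Suppose that adding a point to $N_e$ changes $F$ by a bounded amount $D_eF$. We use the following standard facts.
\begin{itemize}
\item The Doob martingale of $F$ has increments $\sum_e\ex[D_eF\mid\cF_{s-}]\dd\tilde N_e(s)$, where $\tilde N_e$ is the compensated process~\cite{LP}. In particular, resampling Poisson points of total intensity $r$ produces variance $O(r)$. By the Efron--Stein inequality, resampling $r$ fields also gives our free energies variance $O(r)$.
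\item A martingale $M$ with $M_0=0$ and jumps of size at most $\delta$ satisfies $\ex M_1^4\leq C(\ex\langle M\rangle_1^2+\delta^4)$. A sum of $n$ martingale differences $\zeta_i$ has fourth moment at most $Cn^2\max_i\ex\zeta_i^4$. These are Burkholder's inequalities~\cite{HH}.
\item If the jumps of a sequence of vector-valued martingales started at $0$ tend to zero uniformly, and their predictable brackets converge in probability to a continuous deterministic limit, then they converge to the centred Gaussian process with that covariance~\cite[Theorem~7.1.4]{EK}.
\end{itemize}

\section{Proof of Proposition~\ref{prop_cav}}

Adding a factor $\psi(\sigma_v,y)$ changes the free energy by $\varphi(x_v,y)$. Adding an edge $vw$ changes it by
\begin{equation}\label{eqedge}
D_{vw}F_n=\varphi(x_v,x_w)+O(\Cov(\sigma_v,\sigma_w)).
\end{equation}
Hence the derivative of $\ex F_n(\nu+s\rho,b)$ is $dn\,\ex\cE(\pi_G,\rho)-\frac d2n\,\ex\cE(\pi_G,\pi_G)+O(n\ex\eps_G)$. This is \eqref{eqA}.

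Let $d'=(1-|\nu|)d$. Let $G_n,G_{n+1}$ be the systems of the two sizes, and let $G'$ be $G_{n+1}$ without its last vertex. We obtain $G_n$ from $G'$ by adding $\Po(\frac{d'n}{2(n+1)})$ uniform edges. We obtain $G_{n+1}$ by adding a vertex with $\Po(\frac{d'n}{n+1})$ uniform neighbours and $O(1/n)$ loops on average. If $k$ old spins are involved, then either operation reweights $G'$ by a function whose values are within a factor $C^k$ of each other, whatever the new field is.

Poisson variables have all exponential moments. So Lemma~\ref{lem_local} gives
\begin{align}
\ex[F_{n+1}-F_n\mid G']&=\cB_\nu(\pi_{G'})+O(\eps_{G'}+|b|),\label{eqBc}\\
\ex[\|\pi_G-\pi_{G'}\|+\eps_G\mid G']&=O(\eps_{G'})\qquad(G=G_n,G_{n+1}).\label{eqDc}
\end{align}
It also shows that, given $G'$, the law of the marginal $x_{n+1}$ is within $O(\eps_{G'}+|b|)$ of $\BP_\nu(\pi_{G'})$. Given $G'$, we have $G_n=G'$ with probability at least $e^{-d/2}$. Hence $\ex\eps_{G'}\leq C\ex_n\eps_G$, and \eqref{eqB} and \eqref{eqD} follow.

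For \eqref{eqC}, let $G=G_{n+1}$, $\xi=\pi_G-\BP_\nu(\pi_G)$ and $\phi(x)=\int_0^x\xi(y)\dd y$. Define $\phi'$ in the same way from $G'$. Since the vertices are exchangeable,
\[
\ex\|\xi\|^2\leq\ex\int_0^1\xi(x)^2\dd x=\ex\Big[\phi(x_{n+1})-\int\phi\dd\BP_\nu(\pi_G)\Big].
\]
Both $\phi$ and $\phi'$ are $1$-Lipschitz, and $\|\phi-\phi'\|_\infty\leq C\|\pi_G-\pi_{G'}\|$. By \eqref{eqDc} we may therefore replace $(\phi,\pi_G)$ by $(\phi',\pi_{G'})$ at a cost of $O(\ex\eps_{G'})$. After this replacement the conditional expectation given $G'$ is $O(\eps_{G'}+|b|)$. Finally, \eqref{eqD} transfers the bound from $n+1$ to $n$.\qed

\section{Proof of Proposition~\ref{prop_phase}}\label{sec_phase}

The model with parameter $\nu$ is of the same type as the original one, and it has no edges if $|\nu|=1$. So it suffices to treat $\nu=0$. For the same reason, the lemmas of this section apply to every $\nu$.

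\subsection{Stability}
\begin{lemma}\label{lem_mono}
If $\pi$ and $\BP(\pi)$ are comparable, then $\cB(\BP(\pi))\geq\cB(\pi)+\frac d2\cE(\BP(\pi)-\pi)$ and $\cB(\pi)\leq f$.
\end{lemma}
\begin{proof}
Suppose that $\xi=\BP(\pi)-\pi\geq0$; the other case is symmetric. For $\pi_r=\pi+r\xi$ we have $\BP(\pi_r)-\pi_r\geq(1-r)\xi$. The first claim follows by integrating \eqref{eqlin}. The iterates of $\pi$ increase to a fixed point and $\cB$ increases along them, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem_stable}
If $\pi\in\cM$, then $\lambda(L_\pi)\leq1$.
\end{lemma}
\begin{proof}
Add a small $b>0$ to the field $\vh$, and let $\pi=\pi_0\leq\pi_1\leq\cdots$ be the iterates of $\pi$ under the perturbed operator. Put $\xi_j=\pi_{j+1}-\pi_j$, so that $\xi_0\neq0$. By compactness, the largest Bethe value of a perturbed fixed point is at most $f+o(1)$ as $b\to0$. Thus Lemma~\ref{lem_mono} and \eqref{eqord} give $\max_j\|\xi_j\|\to0$.

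Suppose that $\lambda(L_\pi)>1$, and choose $k$ with $L_\pi^k1\geq3$. By \eqref{eqlin} and continuity there is $\delta>0$ such that, for small $b$, we have $\|\xi_{j+k}\|\geq2\|\xi_j\|$ whenever $\|\pi_{j+k}-\pi\|\leq\delta$. So there is a first $J$ with $\|\pi_J-\pi\|>\delta$. Then $\delta\leq\sum_{j<J}\|\xi_j\|\leq2k\max_j\|\xi_j\|$, which is false for small $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_phase}(i)]
For a vertex $w$ at depth $k$, let $I_w$ be the change in $Y^k_\pi$ when the value at $w$ moves from $0$ to $1$. Then $0\leq I_w\leq C\theta^k$. All messages that enter the path from $w$ to the root have law $\pi$. So the Mecke formula and Lemmas~\ref{lem_gap} and~\ref{lem_stable} give $\ex\sum_wI_w=\int_0^1L_\pi^k1\dd x\leq C$. By the Efron--Stein inequality, $\ex\Var(Y^k_\pi\mid\TT)\leq\ex\sum_wI_w^2\leq C\theta^k$.

Since $\BP(\pi)=\pi$, the sequence $X^k_\pi$ is a bounded martingale, and every $Y^k_\pi$ has law $\pi$. The assertion follows. Note also that the limit $X_\pi$ satisfies the tree recursion almost surely.
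\end{proof}

\subsection{The Bethe formula}
Let $y$ be a measurable function from rooted trees with fields to $[0,1]$. Write $y_v$ for its value on $\TT$ rerooted at $v$, and put
\[
P(y)=\ex\Big[H(y_o)+h_o(y_o-\tfrac12)+\frac12\sum_{v\sim o}\Gamma(y_o,y_v)\Big].
\]

\begin{proof}[Proof of Proposition~\ref{prop_phase}(ii)]
By compactness, for every $\delta>0$ there is $C_\delta$ with $\cB\leq f+\delta+C_\delta\eta_0^2$. Sum \eqref{eqB} over the sizes below $n$, and average over $b\in[0,n^{-1/2}]$. By \eqref{eqC} and \eqref{eqavg}, we get $\limsup n^{-1}\ex F_n(0,0)\leq f$.

If $y$ depends only on a bounded neighbourhood of the root, then Theorem~\ref{thm_R} and local convergence give $P(y)\leq\liminf n^{-1}\ex F_n(0,0)$. The $O(1)$ expected loops and multiple edges do not matter. By $L^1$-approximation and the unimodularity of $\TT$, this inequality extends to all measurable $y$.

It remains to show that $P(X_\pi)=\cB(\pi)$ for $\pi\in\cM$. Let $x_{v\to w}$ be the value of $X_\pi$ on the component of $v$ after the edge $vw$ is deleted. For $y=X_\pi$, the optimal coupling on $vw$ is the product of the Bernoulli laws with means $x_{v\to w},x_{w\to v}$, reweighted by $\psi$. Write $t_{vw}=y_v\varphi(1,x_{w\to v})+(1-y_v)\varphi(0,x_{w\to v})$. Substituting gives
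\begin{align*}
\Gamma(y_v,y_w)&=t_{vw}+t_{wv}-\varphi(x_{v\to w},x_{w\to v}),\\
H(y_o)+h_o(y_o-\tfrac12)&=\log\sum_{s=0,1}e^{h_o(s-1/2)}\prod_{v\sim o}\psi(s,x_{v\to o})-\sum_{v\sim o}t_{ov}.
\end{align*}
The $t$-terms cancel in expectation by unimodularity, and what remains is $\cB(\pi)$.
\end{proof}

The proof shows that
\begin{equation}\label{eqprimal}
P(y)\leq f=P(X_\pi)\qquad\text{for all measurable $y$ and all }\pi\in\cM.
\end{equation}

\subsection{The phases are ordered}
\begin{proof}[Proof of Proposition~\ref{prop_phase}(iii)]
Let $\pi,\pi'\in\cM$, $y=X_\pi$ and $y'=X_{\pi'}$. By \eqref{eqsuper} we have $P(y\vee y')+P(y\wedge y')\geq2f$. So $y\vee y'$ also maximises $P$. Every maximiser $\tilde y$ with values in $(0,1)$ satisfies
\[
H'(\tilde y_o)+h_o+\sum_{v\sim o}\partial_1\Gamma(\tilde y_o,\tilde y_v)=0\qquad\text{almost surely.}
\]
To see this, perturb $\tilde y$ on trees where the root has bounded degree and the values at the root and its neighbours lie in a compact subset of $(0,1)$, and use unimodularity.

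Compare this equation for $y'$ and for $y\vee y'$. By \eqref{eqsuper}, if $y_o\leq y_o'$, then $y_v\leq y'_v$ for all $v\sim o$. By unimodularity this implication holds at every vertex. Hence almost surely $y_v-y_v'$ does not take both signs on $\TT$.

Suppose that $\fs^{-1}(X_\pi)-\fs^{-1}(X_{\pi'})$ exceeds some $\delta>0$ with positive probability, and is below $-\delta$ with positive probability. Then with positive probability $\TT$ consists of one tree of each kind, with the two roots joined by a path of $\ell$ vertices of degree two. The path changes the difference at either root by at most $C\theta^\ell$. For large $\ell$ both signs therefore occur on $\TT$, a contradiction. So $X_\pi\leq X_{\pi'}$ almost surely, or the reverse.
\end{proof}

\section{Proof of Proposition~\ref{prop_iso}}

The functions $n^{-1}\ex F_n(\,\cdot\,,0)$ are uniformly Lipschitz on $\Theta$. By Proposition~\ref{prop_phase}(ii), $f(\nu)$ is therefore continuous, and $\{(\nu,\pi):\pi\in\cM(\nu)\}$ is compact. For $\nu\in\Theta$ and $\rho\in\cP$ put
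\[
g_{\nu,\rho}(s)=f(\nu+s\rho)-\tfrac d2s\,\cE(\rho,\rho)\qquad(0\leq s\leq1-|\nu|).
\]
Its values at the endpoints are $f(\nu)$ and $\cB_\nu(\rho)$.

\begin{lemma}\label{lem_deriv}
Suppose that $\cE(\pi-\rho)\geq-a$ for all $s\in[s_1,s_2]$ and all $\pi\in\cM(\nu+s\rho)$. Then $g_{\nu,\rho}(s_2)\leq g_{\nu,\rho}(s_1)+\frac d2a(s_2-s_1)$.
\end{lemma}
\begin{proof}
Fix $s$. Choose the number of vertices uniformly from $[n,2n)$, and choose $b$ uniformly from $[0,n^{-1/2}]$. By \eqref{eqC} and \eqref{eqavg}, every limit law of $\pi_G$ is supported on the fixed points of $\BP_{\nu+s\rho}$. By \eqref{eqB} and Proposition~\ref{prop_phase}(ii), the mean of $\cB_{\nu+s\rho}$ under such a law is $f(\nu+s\rho)$. So the law is supported on $\cM(\nu+s\rho)$. Now divide \eqref{eqA} by the number of vertices, average in the same way, and integrate over $s$. Fatou's lemma completes the proof.
\end{proof}

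The next lemma is where the spectral gap enters. Near a phase, two approximate fixed points differ essentially by a multiple of a positive eigenvector, and $\cE$ is positive in that direction.

\begin{lemma}\label{lem_sign}
Let $\rho_0\in\cM(\nu_0)$. There are $\delta,c,C>0$, depending on $(\nu_0,\rho_0)$, such that the following holds. If $(\nu,\rho)$ is within $\delta$ of $(\nu_0,\rho_0)$, $0\leq s\leq1-|\nu|$ and $\dist(\pi,\cM(\nu_0))\leq\delta$, then
\[
\cE(\pi-\rho)\geq c\,(\fm(\pi)-\fm(\rho))^2-C\eta_\nu(\rho)^2-C\eta_{\nu+s\rho}(\pi)^2.
\]
\end{lemma}
\begin{proof}
Put $\xi=\pi-\rho$, $\alpha=1-|\nu|-s$, $\bar\rho=(1-|\nu|)\rho+\nu$ and $L=L_{\bar\rho,\bar\rho+\alpha\xi}$. Then $\xi=\BP(\bar\rho+\alpha\xi)-\BP(\bar\rho)+r$ with $\|r\|\leq\eta_\nu(\rho)+\eta_{\nu+s\rho}(\pi)$. By \eqref{eqlin},
\begin{equation}\label{eqres}
\langle g,\xi\rangle=\langle\alpha Lg,\xi\rangle+\langle g,r\rangle.
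\end{equation}
Lemma~\ref{lem_stable} for the model $\nu_0$ says that $(1-|\nu_0|)\lambda(L_{(1-|\nu_0|)\rho_0+\nu_0})\leq1$. By continuity there is $\delta_1>0$ such that $\alpha\lambda(L)\leq\kappa^{-1/2}$ if $\delta\leq\delta_1$ and $\|\pi-\rho_0\|\leq\delta_1$.

Assume first that $\|\pi-\rho_0\|\leq\delta_1$. For Lipschitz $g$, the function $g_0=g-e_L(g)g_L$ satisfies $\|(\alpha L)^kg_0\|_\infty\leq C\kappa^{k/2}\|g\|_{\Lip}$ by Lemma~\ref{lem_gap}. Iterating \eqref{eqres} for $g_0$ gives
\[
\langle g,\xi\rangle=a\,e_L(g)+O(\|g\|_{\Lip}\|r\|),\qquad\text{where }a=\langle g_L,\xi\rangle.
\]
The kernel of $\cE$ is smooth and bounded away from zero. Applying this expansion in each of its two variables yields $\cE(\xi)\geq ca^2-C|a|\|r\|-C\|r\|^2$. Taking $g=1$ gives $\fm(\pi)-\fm(\rho)=a+O(\|r\|)$, and the claim follows.

Now assume that $\|\pi-\rho_0\|>\delta_1$. Then $\pi$ is within $\delta$ of some $\pi_0\in\cM(\nu_0)$ with $\|\pi_0-\rho_0\|\geq\delta_1-\delta$. The phases $\pi_0$ and $\rho_0$ are comparable. So \eqref{eqord} gives $\cE(\pi-\rho)\geq c\delta_1^2$ if $\delta$ is small enough.
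\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_iso}]
(i) Write $g=g_{\nu,\rho}$. Since $\rho$ is a fixed point of every $\BP_{\nu+s\rho}$, we have $g(s)\geq g(0)$, with equality exactly when $\rho\in\cM(\nu+s\rho)$. Let $s_0$ be maximal such that $g$ is constant on $[0,s_0]$, and suppose that $s_0<1-|\nu|$. For $s$ slightly above $s_0$, every $\pi\in\cM(\nu+s\rho)$ is close to $\cM(\nu+s_0\rho)$. Lemma~\ref{lem_sign} at $(\nu+s_0\rho,\rho)$ then gives $\cE(\pi-\rho)\geq0$. By Lemma~\ref{lem_deriv} we get $g(s)\leq g(s_0)$, contrary to the choice of $s_0$. So $g$ is constant.

Uniqueness is clear for $s=1-|\nu|$. Otherwise let $\pi\in\cM(\nu+s\rho)$, $\tau=s/(1-|\nu|)$ and $\bar\pi=(1-\tau)\pi+\tau\rho$. Since $\pi$ is comparable with $\rho$, the measure $\bar\pi$ is comparable with $\BP_\nu(\bar\pi)=\pi$. Lemma~\ref{lem_mono} gives
\[
f(\nu)=g(s)=\cB_\nu(\bar\pi)-\tfrac d2s(1-\tau)\cE(\pi-\rho)\leq f(\nu)-\tfrac d2s(1-\tau)\cE(\pi-\rho).
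\]
Hence $\pi=\rho$ by \eqref{eqord}.

(ii) By compactness it suffices to bound $\cB_\nu(\rho)$ for $(\nu,\rho)$ near a given point $(\nu_0,\rho_0)$. If $\rho_0\notin\cM(\nu_0)$, then $\eta_{\nu_0}(\rho_0)>0$ or $\cB_{\nu_0}(\rho_0)<f(\nu_0)$, and continuity suffices. If $\rho_0\in\cM(\nu_0)$, then $\cM(\nu_0+s\rho_0)\subseteq\cM(\nu_0)$ for all $s$, by (i). So for $(\nu,\rho)$ close to $(\nu_0,\rho_0)$, all the sets $\cM(\nu+s\rho)$ lie within $\delta$ of $\cM(\nu_0)$. Lemmas~\ref{lem_sign} and~\ref{lem_deriv} now give $\cB_\nu(\rho)\leq f(\nu)+C\eta_\nu(\rho)^2$.

(iii) The first assertions follow from $\Delta_\nu\geq\eta_\nu^2$. Apply Lemma~\ref{lem_sign} with $\nu=\nu_0=0$, and cover $\cM$ by finitely many of the resulting neighbourhoods. This gives \eqref{eqIII} when $\dist(\pi,\cM)\leq\delta$, for some $\delta>0$. On the compact set of triples $(\rho,\tau,\pi)$ with $\dist(\pi,\cM)\geq\delta$, the function $\Delta_{\tau\rho}(\pi)$ is positive by (i). Hence \eqref{eqIII} holds there too if $C_1$ is large.
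\end{proof}

\section{Proof of Proposition~\ref{prop_mean}}

Fix $\rho\in\cM$. Abbreviate $A_k(\tau,b)=\ex R_k(\rho,\tau,b)$, $\Delta=\Delta_{\tau\rho}(\pi_G)$ and $Q=(\fm(\pi_G)-\fm(\rho))^2$. Propositions~\ref{prop_cav} and~\ref{prop_iso} give
\begin{align}
A_{k+1}-A_k&=-\ex_k\Delta+O(\ex_k\eps_G+|b|),\label{eqI}\\
\partial_\tau A_k&=-\tfrac d2k\,\ex_k\cE(\pi_G-\rho)+O(k\,\ex_k\eps_G).\label{eqII}
\end{align}
Below, $k$ is always within a constant factor of $n$. We average over two kinds of windows. On the \emph{wide} window $|b|\leq2/\sqrt n$, the average of $\ex_k\eps_G+|b|$ is $O(n^{-1/2})$ by \eqref{eqavg}. Let $\bar Q_k(\tau)$ be the average of $\ex_kQ$ over the wide window.

Since $\fm(\pi_G)$ increases with $b$, its expected increase on $[0,n^{-1/2}]$ is $O(\bar Q_k^{1/2})$. So for $\gamma\leq1$, on the \emph{narrow} window $0\leq b\leq\gamma/\sqrt n$,
\begin{equation}\label{eqnarrow}
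\text{the average of }\ \ex_k\eps_G+|b|\ \text{ is at most }\ Cn^{-1/2}\big(\gamma+\gamma^{-1}\bar Q_k(\tau)^{1/2}\big)+C/n.
\end{equation}

\subsection{A first upper bound}
Sum \eqref{eqI} over $\lfloor n/2\rfloor\leq k<n$ and average over the wide window. Since $\Delta\geq0$, we get $A_n(\tau,0)\leq A_{\lfloor n/2\rfloor}(\tau,0)+C\sqrt n$. Hence $A_n(\tau,0)\leq C\sqrt n$.

\subsection{The lower bound}
Extend $A_x$ to real $x$ by linear interpolation. Given $\tau_1\in[0,1]$, put $x(\tau)=ne^{C_1(\tau-\tau_1)}$ and $k=\lfloor x(\tau)\rfloor$. By \eqref{eqI}, \eqref{eqII}, \eqref{eqD} and \eqref{eqIII},
\[
\frac{\mathrm d}{\mathrm d\tau}A_{x(\tau)}(\tau,b)=-x\,\ex_k\Big[\tfrac d2\cE(\pi_G-\rho)+C_1\Delta\Big]+O(n\ex_k\eps_G+n|b|)\leq-cn\,\ex_kQ+Cn(\ex_k\eps_G+|b|).
\]
At $\tau=1$ there are no edges, and $A_x(1,0)=0$. Integrating and using \eqref{eqavg}, we get
\[
cn\int_{\tau_1}^1\ex_kQ\dd\tau\leq A_n(\tau_1,0)+Cn\int_{\tau_1}^1\ex_k\eps_G\dd\tau+Cn|b|.
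\]
Averaging over the wide window and using the first upper bound gives $\int_{\tau_1}^1\bar Q_k\dd\tau\leq Cn^{-1/2}$. Now average the same inequality over the narrow window. By \eqref{eqnarrow} and Cauchy--Schwarz, $A_n(\tau_1,0)\geq-C\sqrt n(\gamma+n^{-1/4}/\gamma)$. Take $\gamma=n^{-1/8}$.

\subsection{The averaged upper bound}
Let $\bar A_n=\tau_0^{-1}\int_0^{\tau_0}A_n(\tau,0)\dd\tau$ and $\omega=\tau_0\sqrt n$. If $\omega\leq1$, then the claim follows from the first upper bound. So let $\omega>1$.

Average over $\lfloor n/2\rfloor\leq k<n$, over $\tau\in[0,\tau_0]$ and over the wide window. We already know that $|A_k|\leq C\sqrt n$ in this range. So \eqref{eqI} shows that the average of $\ex_k\Delta$ is $O(n^{-1/2})$, and \eqref{eqII} shows that the average of $\ex_k\cE(\pi_G-\rho)$ is $O(1/\omega)$. By \eqref{eqIII}, the average of $\bar Q_k$ is $O(1/\omega)$.

Now average \eqref{eqI} over the narrow window with $\gamma=\omega^{-1/4}$. By \eqref{eqnarrow},
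\[
\bar A_n\leq\bar A_{\lfloor n/2\rfloor}+C\sqrt n\,\omega^{-1/4}=\bar A_{\lfloor n/2\rfloor}+C\tau_0^{-1/4}n^{3/8}.
\]
Iterating this inequality until $\omega\leq1$ completes the proof.\qed

\section{Proof of Proposition~\ref{prop_lim}}

Give each pair $(v,w)\in[n]^2$ a Poisson process $N_{vw}$ of rate $d/(2n)$ on $[0,1]$. The model $\tau\rho$ uses the edges that arrive by time $1-\tau$. Let $\cF_s$ be generated by the fields $h_v$ and the edges up to time $s$. Put $s_n=1-n^{-1/4}$ and
\[
U_n(\rho,t,z)=n^{-1/2}\,\ex\big[R_n(\rho,t/\sqrt n,z/\sqrt n)\mid\cF_{s_n}\big]\qquad(0\leq t\leq n^{1/4}).
\]
By Section~\ref{sec_mart}, the variance of $R_n$ is $O(n)$ and its conditional variance is $O(n^{3/4})$. So $U_n-n^{-1/2}R_n\to0$ in $L^2$. By Proposition~\ref{prop_mean}, $U_n(\rho,t,z)$ is bounded in $L^2$. The function $U_n$ is convex and $1$-Lipschitz in $z$, $C$-Lipschitz in $t$, and $Ct$-Lipschitz in $\rho$. Hence $(U_n)$ is tight for locally uniform convergence.

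Fix a countable dense set $\cM_0\subseteq\cM$. We keep the abbreviations $\Delta$ and $Q$, now evaluated at $(\tau,b)=(t,z)/\sqrt n$.

\subsection{The Gaussian process}
Take a $\Po(dt)$ Galton--Watson tree with fields, and attach $\Po(d(1-t))$ independent copies of $\TT$ to each vertex. Carrying out the second step twice, independently, gives two coupled copies $\TT_1,\TT_2$ of $\TT$. By Proposition~\ref{prop_phase}(i), the limit $\pi\otimes_t\pi'$ exists. It is the law of $(X_\pi(\TT_1),X_{\pi'}(\TT_2))$. It is continuous in $t$, since the approximation by depth-$k$ functions is uniform in $t$.

Let $X_\rho^k(v)$ be the value of $X^k_\rho$ on the depth-$k$ neighbourhood of $v$ in the graph at time $1$, or $0$ if that neighbourhood is not a tree. Define
\[
W_{n,k}(\rho)=\frac1{\sqrt n}\sum_v\big(a_\rho(h_v)-\cV(\rho)\big)+\frac1{\sqrt n}\sum_{v,w}\int_0^1\ex\big[\varphi(X^k_\rho(v),X^k_\rho(w))\mid\cF_{s-}\big]\dd\tilde N_{vw}(s).
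\]
The first sum obeys the classical central limit theorem. Given the fields, the second sum is a martingale with jumps $O(n^{-1/2})$.

Consider the bracket of the martingales for $(\rho,k)$ and $(\rho',l)$. Write each product of conditional expectations in terms of two conditionally independent completions of the graph. These completions converge locally in probability to $(\TT_1,\TT_2)$ with $t=s$. So the density of the bracket at time $s$ converges in probability to $\frac d2\ex[\varphi(x_1,x_2)\varphi(x_1',x_2')]$, where the $(x_i,x_i')$ are independent copies of $(X^k_\rho(\TT_1),X^l_{\rho'}(\TT_2))$. The variable $N_n$ corresponds to the constant integrand $1$.

Hence the $W_{n,k}(\rho)$ and $N_n$ converge jointly to centred Gaussians $W_k(\rho)$ and $N$. As $k\to\infty$, the variable $W_k(\rho)$ converges in $L^2$ to some $W'(\rho)$. Computing covariances shows that $W(\rho)=W'(\rho)-\cE(\rho,\rho)N$ is independent of $N$ and has covariance $\Sigma$. Since $\ex|X_\rho-X_{\rho'}|=\|\rho-\rho'\|$, we have $\Var(W'(\rho)-W'(\rho'))\leq C|\fm(\rho)-\fm(\rho')|$. By Kolmogorov's criterion, $W'$ and $W$ have continuous versions.

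\begin{lemma}\label{lem_four}
Fix $\rho,t,z$, and suppose that $\ex_n[\Delta+\eps_G]\to0$ along a sequence of $n$. Then along that sequence
\[
\limsup\ex\big(U_n-\ex U_n-W_{n,k}(\rho)\big)^4\leq C\limsup\ex_nQ+C\theta^k.
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop_iso}, $\dist(\pi_G,\cM)\to0$ in probability. In particular, $\ex\|\pi_G-\rho\|^2=\ex Q+o(1)$. For a fixed finite set $I$ of vertices, the event that no edge meets $I$ is independent of $G-I$ and has probability bounded below. So $\eps_{G-I}\to0$ in probability. By Lemma~\ref{lem_local}, also $\|\pi_{G-I}-\pi_G\|\to0$ in probability.

First expose the fields one at a time. Let $\zeta_v$ be the martingale differences of $\ex[F_n\mid\cF_0]-\sum_va_\rho(h_v)$. The free energy $F(G-v)$ does not depend on $h_v$. By Lemma~\ref{lem_local}, uniformly in $h_v$,
\[
\ex[F_n-F(G-v)\mid G-v,h_v]=a_\rho(h_v)+O(\|\pi_{G-v}-\rho\|+\eps_{G-v})+o(1).
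\]
Thus $\ex\zeta_v^4\leq C\ex Q+o(1)$, and Burkholder's inequality bounds the contribution of the fields.

Next expose the edges. Let $S=n^{-1}\sum_v|x_v-X_\rho^k(v)|$. By \eqref{eqedge} and Section~\ref{sec_mart}, the edge part of $U_n-\ex U_n-W_{n,k}(\rho)$ is a martingale with jumps $O(n^{-1/2})$. Its bracket is at most $C\int_0^1\ex[S+\eps_G\mid\cF_s]\dd s+Cn^{-1/4}$. Its fourth moment is therefore at most $C\ex S^2+o(1)$.

To bound $\ex S^2$, take two vertices, and let $I$ be the set of vertices at distance less than $k$ from them. Condition on the system on $I$ and on the number of edges that leave each vertex of $I$. With high probability $I$ spans two trees, carries no extra factors, and meets no edge arriving after time $1-\tau$. The system $G-I$ is unconditioned, and the edges leaving $I$ end at independent uniform vertices.

By Lemma~\ref{lem_local}, the spins at these endpoints are asymptotically independent in $G-I$. Their marginals are independent samples from $\pi_{G-I}$. So along any subsequence on which $\pi_G$ converges in law to a random $\pi\in\cM$,
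\[
\ex S^2\to\ex\Big[\ex\big[|Y^k_\pi-X^k_\rho|\ \big|\ \pi\big]^2\Big]\leq\ex\big(C\theta^{k/2}+|\fm(\pi)-\fm(\rho)|\big)^2.
\]
The inequality follows from Proposition~\ref{prop_phase}(i) and (iii).
\end{proof}

\subsection{The scaling window}
Call a sequence of sizes $n\to\infty$ \emph{good} if for every $\rho\in\cM_0$ the function $(t,z)\mapsto\ex_n[\Delta+\eps_G]$ tends to zero in $L^1_{\mathrm{loc}}(\mathrm dt\dd z)$, and its restriction to $t=0$ tends to zero in $L^1_{\mathrm{loc}}(\mathrm dz)$.

\begin{lemma}\label{lem_good}
There is a good sequence $(n')$ with $n\leq n'\leq n+n^{3/4}$.
\end{lemma}
\begin{proof}
Sum \eqref{eqI} over $n\leq k\leq n+n^{3/4}$, and average over $|b|\leq n^{-1/2}\log n$. By Proposition~\ref{prop_mean} and \eqref{eqavg}, the average of $\ex_k[\Delta+\eps_G]$ over $k$ and $b$ is $O(n^{-1/4}\log n)$, uniformly in $\rho$ and $\tau$. Average further over a fixed probability measure on $\cM_0$ that charges every point. Also average over $\tau$, with half of the mass at $0$ and the other half uniform on $[0,n^{-1/2}\log n]$. Let $n'$ be the $k$ for which the result is smallest.
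\end{proof}

Fix a good sequence. Pass to a subsequence along which $U_n$, the $W_{n,k}(\rho)$ with $\rho\in\cM_0$, and $N_n$ converge jointly in law. Call the limit of the first component $U$. The function $U(\rho,0,z)$ does not depend on $\rho$, and we denote it by $U(z)$.

\begin{lemma}\label{lem_pde}
Almost surely the following holds for every $\rho\in\cM$. For almost all $(t,z)$ we have $\partial_zU\in\fm(\cM)$ and
\begin{equation}\label{eqpde}
c\,(\partial_zU-\fm(\rho))^2\leq-\partial_tU\leq C\,(\partial_zU-\fm(\rho))^2.
\end{equation}
Moreover, for $\rho\in\cM_0$ and almost all $(t,z)$,
\begin{equation}\label{eqfour}
\ex\big(U-\ex U-W'(\rho)\big)^4\leq C\,\ex(\partial_zU-\fm(\rho))^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\rho\in\cM_0$. The functions $U_n$ and $n^{-1/2}R_n$ are convex and $1$-Lipschitz in $z$, and their difference tends to zero. So the difference $\partial_zU_n-\fm(\pi_G)$ of their derivatives tends to zero in $L^1(\pr\otimes\mathrm dt\dd z)$, locally in $(t,z)$. The proof of \eqref{eqA} also works conditionally, and gives
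\[
\partial_tU_n=-\tfrac d2\,\ex[\cE(\pi_G-\rho)+O(\eps_G)\mid\cF_{s_n}].
\]
Since the sequence is good, $\eps_G$ and $\dist(\pi_G,\cM)$ tend to zero in the same sense. By \eqref{eqord}, $U_n$ satisfies the first two assertions up to errors that vanish in this $L^1$ sense.

Use a Skorokhod coupling. Under locally uniform convergence of functions that are convex in $z$, the $z$-derivatives converge almost everywhere. The $t$-derivatives converge weakly. So the two assertions pass to $U$. For the same reason they extend from $\cM_0$ to all of $\cM$.

Along a further subsequence, $\ex_n[\Delta+\eps_G]\to0$ and $\ex_nQ\to\ex(\partial_zU-\fm(\rho))^2$ for almost all $(t,z)$. Now \eqref{eqfour} follows from Lemma~\ref{lem_four} and Fatou's lemma, on letting $n\to\infty$ and then $k\to\infty$.
\end{proof}

By \eqref{eqpde}, $U$ is non-increasing in $t$. The next lemma shows that for a suitable phase it does not decrease at all.

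\begin{lemma}\label{lem_persist}
Almost surely, $U(z)=\max_{\rho\in\cM}U(\rho,t,z)$ for all $t$ and $z$.
\end{lemma}
\begin{proof}
By continuity it suffices to consider points $z_0$ at which the convex function $U(\cdot)$ has a second order expansion. As $(t,z)\to(0,z_0)$, convexity gives $\partial_zU(\rho,t,z)\to U'(z_0)$. Hence $U'(z_0)=\fm(\rho)$ for some $\rho\in\cM$. For this $\rho$ put
\[
V(t,z)=U(\rho,t,z)-z\,\fm(\rho),\qquad D(t)=V(0,z_0)-V(t,z_0)\geq0.
\]
There is a finite $K$ such that for all $t$ and $z$,
\[
V(t,z)\leq V(0,z)\leq V(t,z_0)+D(t)+K(z-z_0)^2.
\]
By convexity, the one-sided derivatives of $V(t,\cdot)$ at $z_0$ are at most $2\sqrt{KD(t)}$ in absolute value. Integrate the upper bound in \eqref{eqpde} over time, and let $z\downarrow z_0$ through values for which this is valid. We obtain $D(t)\leq4CK\int_0^tD(s)\dd s$. So $D=0$ by Gr\"onwall's inequality.
\end{proof}

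\begin{lemma}\label{lem_max}
Almost surely, $U(z)=\max_{\rho\in\cM}\{W'(\rho)+z\,\fm(\rho)\}$ for all $z$.
\end{lemma}
\begin{proof}
Fix $z_0$ and let $\omega=|z_0|+1$. In this proof constants may depend on $\omega$. Proposition~\ref{prop_mean} and monotonicity in $t$ give $0\leq\ex U(\rho,t,0)\leq C\min\{1,t^{-1/4}\}$. So by \eqref{eqpde},
\[
\int_0^\infty\!\!\int_{-\omega}^\omega\ex(\partial_zU-\fm(\rho))^2\dd z\dd t\leq C.
\]
Thus every interval $[T,2T]$ contains a $t$ for which the inner integral is at most $C/T$. Integrating in $z$ at such times, and using monotonicity again, we get
\begin{equation}\label{eqmeanU}
|\ex U(\rho,t,z)-z\,\fm(\rho)|\leq Ct^{-1/4}\qquad(t\geq2,\ |z|\leq\omega).
\end{equation}

Let $T$ be large. By \eqref{eqpde} and \eqref{eqmeanU}, the average of $\ex(\partial_zU-\fm(\rho))^2$ over $[T,2T]\times[z_0,z_0+1/T]$ is $O(T^{-5/4})$. For each $\rho\in\cM_0$, choose a point $(t_\rho,z_\rho)$ of this rectangle at which both this bound and \eqref{eqfour} hold. For fixed $\delta>0$ and large $T$, Markov's inequality gives
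\[
\pr\big[|U(\rho,t_\rho,z_0)-W'(\rho)-z_0\fm(\rho)|>\delta\big]\leq C\delta^{-4}T^{-5/4}.
\]
Choose a $T^{-9/8}$-net $\cM_T\subseteq\cM_0$ of $\cM$ with $O(T^{9/8})$ points. By the union bound, the maximum of these deviations over $\cM_T$ tends to zero in probability. On the other hand, Lemma~\ref{lem_persist} and the Lipschitz bound in $\rho$ give
\[
U(z_0)\geq\max_{\rho\in\cM_T}U(\rho,t_\rho,z_0)\geq\max_{\rho\in\cM_T}U(\rho,2T,z_0)\geq U(z_0)-CT^{-1/8}.
\]
Let $T\to\infty$ and use the continuity of $W'$. This proves the identity at $z_0$, and both sides are continuous in $z_0$.
\end{proof}

\subsection{All sizes}
\begin{proof}[Proof of Proposition~\ref{prop_lim}]
Lemma~\ref{lem_max} proves the proposition along good sequences. Fix $z$ and write $\Xi_n=n^{-1/2}(F_n(0,z/\sqrt n)-nf)$. Couple all sizes by giving each pair in $\mathbb N^2$ a Poisson process of rate one. The system of size $k$ uses the points below $d/(2k)$.

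Let $n\leq n'\leq n+3n^{3/4}$, and let $\mathcal G$ be generated by the restriction to $[n]$ of the system of size $n'$. For $n\leq k<n'$, the objects added to $G'$ in \eqref{eqBc} are independent of $(G',\mathcal G)$. So Proposition~\ref{prop_iso}(ii) gives
\[
\ex[F_{k+1}-F_k\mid\mathcal G]\leq f+C\,\ex\big[\eta_0(\pi_{G'})^2+\eps_{G'}+|b|\ \big|\ \mathcal G\big].
\]
Sum over $k$, and average over $b$ in an interval of length $n^{-5/8}$ starting at $z/\sqrt n$. By \eqref{eqC}, \eqref{eqDc} and \eqref{eqavg}, the total error has mean $O(n^{3/8})$. Both $F_n$ and $F_{n'}$ have conditional variance $O(n^{3/4})$. Hence $\Xi_{n'}\leq\Xi_n+o(1)$ in probability. Also $N_{n'}-N_n\to0$ in probability.

By Lemma~\ref{lem_good} there are good sequences $n_-\leq n\leq n_+$ within distance $2n^{3/4}$ of $n$. We have $\Xi_{n_+}-o(1)\leq\Xi_n\leq\Xi_{n_-}+o(1)$, and the two outer terms have the same limit law. So $\Xi_n-\Xi_{n_+}\to0$ in probability. This holds for every $z$, and all the functions are $1$-Lipschitz in $z$. The proposition follows.
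\end{proof}

\begin{remark}\label{rem_plus}\rm
Suppose that for $\nu=0$ and $b\geq0$ the measure $\pi_G$ always lies in a closed set $\cP_+$. Then $\cM_+=\cM\cap\cP_+$ is non-empty and $\max_\cM W=\max_{\cM_+}W$ almost surely.

Indeed, the argument of Lemma~\ref{lem_pde} at $t=0$ gives $U'(z)\in\fm(\cM_+)$ for almost all $z>0$. At such $z$ the maximiser in Lemma~\ref{lem_max} has mean $U'(z)$, so it lies in $\cM_+$. Letting $z\downarrow0$ proves the claim for $W'$. Conditioning on $|N|\leq\gamma$ and letting $\gamma\to0$ proves it for $W$.
\end{remark}

\section{Proofs of Corollary~\ref{cor_main} and Theorem~\ref{thm_potts}}

\subsection{Proof of Corollary~\ref{cor_main}}
Part (i) follows from Theorem~\ref{thm_main}, because $\Var\log Z_\GG=O(n)$.

For (ii), let $M=\max_\cM W$ and $\varsigma^2=\max_\pi\Sigma(\pi,\pi)$. If $M$ is Gaussian, then comparing upper tails gives $\Var M\geq\varsigma^2$. But $M$ is a $\varsigma$-Lipschitz function of independent standard normals. So equality holds in the Gaussian Poincar\'e inequality, and $M$ is an affine function of these normals. Each $M-W(\pi)$ is then a non-negative Gaussian, hence constant. As the $W(\pi)$ are centred, they coincide. The converse is clear.

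By \eqref{eqprimal}, we have $f_b\geq f+b\,\fm(\pi)$ for all $\pi\in\cM$. So differentiability at $0$ forces $|\cM|=1$. Conversely, $f\geq f_b-b\,\fm(\pi_b)$ for every phase $\pi_b$ of the model with additional field $b$. If $\cM=\{\pi\}$, then $\pi_b\to\pi$ as $b\to0$, which gives differentiability.

For (iii), let $\pi\leq\pi'$ be distinct phases. The derivative of $a_\pi$ at $h$ is $\ex\fs(h+\sum_{i\leq\vd}\fu(x_i))-\frac12$, so $a_{\pi'}-a_\pi$ is strictly increasing. The integrand in \eqref{eqSigma} is a positive semidefinite kernel, because $\TT_1$ and $\TT_2$ are conditionally independent copies of each other. Hence $\Var(W(\pi)-W(\pi'))>0$. This proves the first claim. It also implies that the maximiser is almost surely unique~\cite[Lemma~2.6]{KP}.

The limit function in Theorem~\ref{thm_main} is therefore differentiable at $z=0$, with derivative $\fm(\hat\pi)$. The Boltzmann average of $\exp(zn^{-1/2}\sum_v\sigma_v)$ equals $Z_\GG(z/\sqrt n)/Z_\GG$. The last claim now follows from the Chernoff bound with small $z$ of either sign.\qed

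\subsection{Reduction to two spins}
Let $\tilde Z=(e^B(q-1))^{n/2}Z_\GG$ for the system \eqref{eqrank2}. Expanding the edge weights as in \cite{BBC,CH} gives
\begin{equation}\label{eqclusters}
\tilde Z=\sum_{A\subseteq E(\GG)}p^{|A|}\prod_K\big(e^{B|K|}+(q-1)^{|K|-e(K)}\big).
\end{equation}
Here $e(K)$ is the number of edges of $A$ in $K$. The two summands correspond to giving $K$ the spin $1$ and the spin $0$. The first assertion of Theorem~\ref{thm_potts} follows from Theorem~\ref{thm_main} and the next lemma.

\begin{lemma}
We have $\ex|\log Z_\GG^{\mathrm{Potts}}-\log\tilde Z|=o(\sqrt n)$.
\end{lemma}
\begin{proof}
Tree components have the same weight in both sums. For any other component, the ratio of its weight in \eqref{eqclusters} to its Potts weight lies in $[1/q,1]$. Draw $A$ from the random cluster distribution, and let $J$ be the number of components that contain a cycle. By Jensen's inequality, $0\leq\log Z_\GG^{\mathrm{Potts}}-\log\tilde Z\leq\ex[J\mid\GG]\log q$.

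Fix $\ell$ and put $r=\sqrt{n\ell}$. At most $n/r$ components have more than $r$ vertices. The expected number of cycles of length at most $\ell$ in $\GG$ is $O_\ell(1)$. Every remaining component with a cycle contains more than $\ell$ edges $e$ with the following property: the ends of $e$ lie in a common component of $A-e$ with at most $r$ vertices.

Adding such an edge to $A-e$ multiplies the weight by $p$, and $Z^{\mathrm{Potts}}_\GG\geq Z^{\mathrm{Potts}}_{\GG-e}$. So the probability that $e\in A$ has this property is at most $p$ times the probability, in the model on $\GG-e$, that its ends share a component with at most $r$ vertices. For a random edge $e$ the latter probability is $O(r/n)$, because $e$ is a uniform non-edge of $\GG-e$. Therefore
\[
\ex J\leq n/r+O_\ell(1)+O(r/\ell)=O(\sqrt{n/\ell})+O_\ell(1).
\]
Since $\ell$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The case $B=0$}
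Let $q>2$ and $d>1$. Put $\alpha=p/(p+q)$ and $\chi(x)=(qx-1)/\sqrt{q-1}$. Then
\[
\psi(x,y)=(1+p/q)\big(1+\alpha\chi(x)\chi(y)\big).
\]
The disordered state $\pi_0=\delta_{1/q}$ is a fixed point, and $L_{\pi_0}1=d\alpha$. Let $\cP_+$ be the set of laws on $[1/q,1]$. By \eqref{eqclusters}, all marginals are at least $1/q$ when $b\geq0$. So by Remark~\ref{rem_plus} the limit equals $\max_{\cM_+}W$.

If $\pi_0$ is a phase, then $W(\pi_0)=0$. For any other $\pi\in\cM_+$ we have $\Sigma(\pi,\pi)>0$. Indeed, the integrand in \eqref{eqSigma} is continuous and non-negative. At $t=1$ it equals $\Var\,\varphi(x_1,x_2)$. This is positive because $\pi$ has an atom at $1/q$, coming from $\vd=0$, and also has mass above $1/q$.

\begin{lemma}\label{lem_first}
If $d\alpha=1$, then $\pi_0\notin\cM$.
\end{lemma}
\begin{proof}
Let $M$ be the limit of the normalised generation sizes of $\TT$. It has mean $1$ and finite moments of all orders. It has the same law as $d^{-1}\sum_{i\leq\vd}M_i$, where the $M_i$ are independent copies of $M$. Let $\pi_\delta$ be the law of $x$ when $\chi(x)=\min\{\delta M,1\}$. In the coordinate $\chi$, Belief Propagation maps non-negative inputs $\chi_i$ to $\alpha\sum\chi_i+O((\sum\chi_i)^2)$. Hence $\eta_0(\pi_\delta)=O(\delta^2)$.

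Let $\zeta=\chi(\sigma)$, where $\sigma$ is Bernoulli with mean $1/q$. Then $\ex\zeta=0$, $\ex\zeta^2=1$ and $\ex\zeta^3=(q-2)/\sqrt{q-1}$. Expanding the logarithms, we find
\begin{align*}
\cB(\pi_\delta)-\cB(\pi_0)&=\ex\log\ex_\zeta\prod_{i\leq\vd}(1+\alpha\zeta\chi_i)-\frac d2\ex\log(1+\alpha\chi_1\chi_2)\\
&=\frac{\delta^2}2+\frac{(q-2)\,\delta^3}{6\sqrt{q-1}}-\frac{\delta^2}2+O(\delta^4).
\end{align*}
Proposition~\ref{prop_iso}(ii) gives $f\geq\cB(\pi_\delta)-O(\delta^4)$. For small $\delta$ this exceeds $\cB(\pi_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_potts}(i)--(iii)]
Consider $g(p)=f-\cB(\pi_0)\geq0$ as a function of $p$, and let $\pi\in\cM_+$ at parameter $p$. In \eqref{eqprimal} at a nearby parameter $p'$, use the function $X_\pi$ and keep its edge couplings. This gives, locally uniformly,
\[
g(p')\geq g(p)+(p'-p)\Lambda(\pi)-O((p'-p)^2),\qquad \Lambda(\pi)=\frac{dq}{2(p+q)^2}\,\ex\frac{\chi(x_1)\chi(x_2)}{1+\alpha\chi(x_1)\chi(x_2)}.
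\]
The functional $\Lambda$ is non-negative, and it is strictly increasing along the chain $\cM_+$. Thus $g$ is locally semiconvex and non-decreasing. It is differentiable outside a countable set, and $|\cM_+|=1$ wherever it is differentiable.

Let $p_c=\sup\{p:g(p)=0\}$ and $\beta_c=\log(1+p_c)$. For small $p$ the operator $\BP$ is a contraction, so $p_c>0$. Lemma~\ref{lem_first} gives $p_c<q/(d-1)$. For $p<p_c$ we have $\cM_+=\{\pi_0\}$, which proves (i). For $p>p_c$ we have $\pi_0\notin\cM_+$, which proves (iii).

At $p_c$ we have $\pi_0\in\cM_+$ and $d\alpha<1$. By \eqref{eqlin}, for all $p$ near $p_c$ the operator $\BP$ is a contraction on a fixed neighbourhood of $\pi_0$. So as $p\downarrow p_c$, the elements of $\cM_+$ stay away from $\pi_0$. Any limit point $\pi\neq\pi_0$ belongs to $\cM_+$ at $p_c$. The limit law at $\beta_c$ is therefore that of a variable which is at least $\max\{0,W(\pi)\}$, with $\Var W(\pi)>0$. This proves (ii).
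\end{proof}

\end{document}
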